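\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\bi{\mathbf i}
\def\ldim{\underline{\dim}_B}
\def\udim{\overline{\dim}_B}

\begin{document}

\title[Sets without box-counting dimension]{Self-affine sets and smooth repellers without box-counting dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the box-counting dimension of a self-affine set need not exist. Our example is generated by maps of $\R^3$ with a common diagonal linear part, and it lifts to a strongly separated example in $\R^4$. For every finite $r$ we also construct a mixing repeller of a $C^r$ expanding map of the two-dimensional torus, and a horseshoe of a $C^r$ diffeomorphism of $\R^3$, whose lower and upper box-counting dimensions differ. In these two cases the ambient dimension is the smallest possible. Finally, we give a $C^\infty$ iterated function system on the plane whose attractor has no box-counting dimension and, for each positive $q\neq1$, a planar self-affine measure which has no $L^q$ dimension.
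\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

This paper concerns the existence of the box-counting dimension for attractors of iterated function systems (IFSs) and for repellers of smooth maps.

A basic task in the dimension theory of dynamical systems is to decide which of the usual notions of dimension agree on a given invariant set; see the survey \cite{BG}. In the conformal case the Hausdorff dimension and the lower and upper box-counting dimensions coincide. This holds for self-similar sets with arbitrary overlaps \cite{F89}, for attractors of $C^1$ conformal IFSs \cite{FH}, for conformal repellers \cite{Bar,GP} and for horseshoes on surfaces \cite{PV,Tak}. In the non-conformal case the Hausdorff dimension can be strictly smaller than the other two, as the carpets of Bedford \cite{Bed} and McMullen \cite{McM} show. The two box-counting dimensions still agree for these carpets and for their higher-dimensional analogues \cite{KP}. It is a folklore question whether they agree for every self-affine set, and likewise for every smooth repeller.

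There is much evidence in favour of a positive answer. Falconer \cite{F88} and Solomyak \cite{Sol} proved that the box-counting dimension exists for almost every translation of an affine IFS whose linear parts have norm less than $1/2$. B\'ar\'any, Hochman and Rapaport \cite{BHR} proved that it exists for strongly irreducible, strongly separated planar self-affine sets. For nonlinear systems, Feng and Simon bounded the upper box-counting dimension of every $C^1$ attractor or repeller by the singularity dimension \cite{FS1}. In \cite{FS2} they showed that the three dimensions agree for almost every translation of several classes of $C^1$ IFSs, and asked whether they agree for a generic $C^1$ IFS. Recently Li, Pan, Tong and Xu \cite{LPTX} proved that they agree for $C^r$-generic surface repellers, $1<r\leq\infty$.

The negative results known to us concern wider classes of sets. The closest to our work is that of Jurga \cite{Jur}, who found a compact invariant set of a toral endomorphism which has no box-counting dimension. Her set is coded by a subshift which is not of finite type, and it is not locally maximal. Baker, Banaji, Feng, Lai and Xiong \cite{BBFLX} found an attractor with the same property for two bi-Lipschitz contractions of the line; by \cite{FH}, such maps cannot be $C^1$ diffeomorphisms. There are also examples generated by infinitely many conformal maps; see \cite{BR}.

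Here we answer the question in the negative, both for self-affine sets and for smooth repellers.

We fix some terminology in order to state the results. For a bounded set $E\subset\R^d$ and $\delta>0$, let $N(E,\delta)$ be the number of \emph{$\delta$-mesh cubes} $\prod_{j=1}^d[k_j\delta,(k_j+1)\delta)$, $k_j\in\Z$, which meet $E$. The lower and upper box-counting dimensions of $E$ are
$$
\ldim E=\liminf_{\delta\to0}\frac{\log N(E,\delta)}{-\log\delta},\qquad
\udim E=\limsup_{\delta\to0}\frac{\log N(E,\delta)}{-\log\delta}.
$$
If they differ, we say that $E$ \emph{has no box-counting dimension}.

In this paper a \emph{$C^r$ IFS} on $\R^d$ is a finite family $\{f_i\}_{i=1}^\ell$ of $C^r$ diffeomorphisms of $\R^d$ with $\sup_x\|D_xf_i\|<1$. Its \emph{attractor} is the non-empty compact set $K$ satisfying $K=\bigcup_i f_i(K)$. We call $K$ \emph{self-affine} if the $f_i$ are affine, and \emph{strongly separated} if the sets $f_i(K)$ are pairwise disjoint. A compact set $K=T(K)$ is a \emph{repeller} of a $C^1$ map $T$ if $DT$ is uniformly expanding on $K$, and $K$ has an open neighbourhood $V$ such that $K$ consists of all points whose forward orbit stays in $V$.

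Let $b\geq2$ be an integer and let $\alpha\in(0,1)$. Put
\begin{equation}\label{e-D}
D_\alpha=\{i+j\alpha:\ i,j\in\{0,\ldots,b-1\}\},
\end{equation}
and
$$
\mathcal D_\alpha=\big(D_\alpha\times\{0\}\times\{0,\ldots,b^2-1\}\big)\cup\big(\{0\}\times\{1,\ldots,b-1\}\times\{0\}\big).
$$
Let $K_{b,\alpha}\subset\R^3$ be the attractor of the affine IFS
\begin{equation}\label{e-aff}
x\mapsto A(x+v),\quad v\in\mathcal D_\alpha,\qquad\mbox{where }A={\rm diag}(b^{-1},b^{-1},b^{-2}).
\end{equation}
The \emph{irrationality exponent} $w(\alpha)\in[2,\infty]$ of an irrational $\alpha$ is the supremum of those $w$ for which $|\alpha-P/Q|<Q^{-w}$ holds for infinitely many rationals $P/Q$. If $w(\alpha)=\infty$, then $\alpha$ is a \emph{Liouville number}.

Our first theorem settles the self-affine question.

\begin{thm}\label{thm-1}
For every integer $b\geq2$ and every irrational $\alpha\in(0,1)$,
$$
\udim K_{b,\alpha}\geq\frac52
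\quad\mbox{and}\quad
\ldim K_{b,\alpha}\leq\frac94+\frac1{2w(\alpha)}+\frac{\log(2+1/b)}{2\log b}.
$$
In particular, if $b\geq5$ and $\alpha$ is a Liouville number, then the self-affine set $K_{b,\alpha}$ has no box-counting dimension.
\end{thm}

For instance, one may take $b=5$ and $\alpha=\sum_{k\geq1}10^{-k!}$. The phenomenon is not confined to Liouville numbers: any $\alpha$ with $w(\alpha)>2$ will do once $b$ is large enough. See Remark \ref{rem-1} for further consequences.

Our second theorem shows that for repellers the failure occurs already on surfaces, and arbitrarily close to a linear map.

\begin{thm}\label{thm-2}
Let $r\in\N$ and $\epsilon>0$. There is a $C^r$ function $g:\R/\Z\to\R$ with $\|g\|_{C^r}<\epsilon$ such that
$$
T(x,y)=(8x+g(y),\,64y)
$$
is an expanding map of $\R^2/\Z^2$ which has a repeller $K$ with
$$
\ldim K\leq\frac{\log120}{\log64}+\epsilon,\qquad
\udim K\geq\frac{\log120}{\log64}+\frac{\log(6/5)}{(4r+1)\log64}.
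$$
The map $T|_K$ is conjugate to a full shift, and $K$ is the strongly separated attractor of a $C^r$ IFS on $\R^2$.
\end{thm}

Thus $K$ has no box-counting dimension when $\epsilon$ is small. The ambient dimension cannot be lowered, because one-dimensional repellers are conformal. The theorem shows that genericity in \cite{LPTX} is needed even for the existence of the box-counting dimension, at least when $r$ is finite. It may also be compared with the work of Falconer, Fraser and Lee \cite{FFL}. They proved existence for separated, dominated triangular systems in which the weakly contracted coordinate does not depend on the strongly contracted one. Our IFS is triangular in the opposite way.

The gap in Theorem \ref{thm-2} shrinks as $r$ grows. If overlaps are allowed, there is an infinitely smooth planar example.

\begin{thm}\label{thm-3}
There is a $C^\infty$ IFS on $\R^2$, consisting of maps of the form $f_i(x,y)=(\varphi_i(x),\psi_i(y))$, whose attractor has no box-counting dimension.
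\end{thm}

The counterexamples in Theorems \ref{thm-1} and \ref{thm-3} are direct products of conformal IFSs with contraction ratios less than $1/2$. So by \cite[Theorem 1.6]{FS2}, the box-counting dimension does exist for almost every small translation of them.

We next turn to measures. For a compactly supported probability measure $\mu$ on $\R^d$ and $q>0$, let $S_q(\mu,\delta)=\sum_Q\mu(Q)^q$, where $Q$ runs over the $\delta$-mesh cubes. For $q\neq1$, the lower and upper \emph{$L^q$ dimensions} $\underline D_q(\mu)$ and $\overline D_q(\mu)$ are the lower and upper limits of
$$
\frac{\log S_q(\mu,\delta)}{(q-1)\log\delta}\qquad\mbox{as }\delta\to0.
$$
The case $q=2$ is the correlation dimension. The measure $\mu$ is \emph{self-affine} if $\mu=\sum_ip_i\,\mu\circ f_i^{-1}$ for an affine IFS $\{f_i\}$ and a probability vector $(p_i)$.

\begin{thm}\label{thm-4}
For every $q>0$ with $q\neq1$, there is a self-affine measure $\mu$ on $\R^2$ such that $\underline D_q(\mu)<\overline D_q(\mu)$.
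\end{thm}

Peres and Solomyak \cite{PS} proved that these dimensions exist for all self-conformal measures, so there is no such example on the line. The entropy dimension, which corresponds to $q=1$, exists for every self-affine measure, since these measures are exact dimensional \cite{Feng}.

By adding coordinates we obtain separated and invertible versions of the examples. A \emph{horseshoe} is a locally maximal hyperbolic set on which the dynamics is conjugate to a two-sided full shift.

\begin{cor}\label{cor-5}
Each of the following classes contains a set which has no box-counting dimension:
\begin{itemize}
\item[(i)] strongly separated self-affine sets in $\R^4$;
\item[(ii)] topologically mixing repellers of $C^\infty$ maps of $\R^3$;
\item[(iii)] horseshoes of $C^r$ diffeomorphisms of $\R^3$, for any given $r\in\N$;
\item[(iv)] horseshoes of $C^\infty$ diffeomorphisms of $\R^4$.
\end{itemize}
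\end{cor}

By \cite{PV,Tak}, the ambient dimension in (iii) is optimal.

All our constructions start from a feature of the carpets in \cite{Bed,McM}. To locate a point at a given scale one needs an early block of symbols, which is seen by all coordinates, and a late block, which is seen only by the weakly contracted ones. Different words dominate the count in the two blocks. Jurga \cite{Jur} exploited this by restricting the ways in which words may follow each other. That is impossible for an IFS, where all concatenations are allowed. We arrange instead that the early block changes the number of cubes produced by the late block, and that it does so only at certain scales. In Theorems \ref{thm-1} and \ref{thm-4} these scales are selected by the rational approximations of $\alpha$. Parameters which are extremely close to exact overlaps were used for a different purpose in \cite{Bak,BK}. In Theorems \ref{thm-2} and \ref{thm-3} the scales are selected by perturbations of rapidly decreasing size, a device familiar from Misiurewicz's examples in entropy theory \cite{Mis}.

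Section \ref{S-2} collects some counting estimates. Theorems \ref{thm-1}--\ref{thm-4} are proved in Sections \ref{S-3}--\ref{S-6}, respectively. In Section \ref{S-7} we deduce Corollary \ref{cor-5} and state the cases which we leave open.

\section{Preliminaries}\label{S-2}

We write $a\lesssim a'$ if $a\leq Ca'$, where $C$ may depend on the system under consideration and on fixed exponents, but not on the scale or on the words involved.

\subsection{Covering numbers and moment sums}

The following two facts will be used without comment. If $E$ lies within distance $\lesssim\delta$ of a set with $M$ elements, then $N(E,\delta)\lesssim M$. If the points of a finite set $F$ are at mutual distance $\gtrsim\delta$, then every cube of side $\delta$ contains $\lesssim1$ of them, and so $N(F,\delta)\gtrsim\#F$.

\begin{lem}\label{lem-moment}
Let $\nu$ be a probability measure carried by a bounded set $E$, and let $m$ be the largest mass of a $\delta$-mesh cube. Then
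\begin{align*}
m^{q-1}&\leq S_q(\nu,\delta)\leq N(E,\delta)^{1-q}&&\mbox{if }0<q<1,\\
N(E,\delta)^{1-q}&\leq S_q(\nu,\delta)\leq m^{q-1}&&\mbox{if }q>1.
\end{align*}
\end{lem}

\begin{proof}
The bounds involving $m$ follow by writing $\nu(Q)^q=\nu(Q)\nu(Q)^{q-1}$ for the cubes of positive mass. The other two follow from H\"older's inequality.
\end{proof}

\subsection{Expansions with digits in $D_\alpha$}

Fix $b\geq2$ and $\alpha\in(0,1)$, and let $D_\alpha$ be as in \eqref{e-D}. For $n\in\N$ set
$$
X_n=\Big\{\sum_{k=1}^nd_kb^{-k}:\ d_k\in D_\alpha\Big\}
=\{b^{-n}(u+v\alpha):\ u,v\in\{0,\ldots,b^n-1\}\}
$$
and
$$
\xi_n=N(X_n,b^{-2n}).
$$
Note that $X_n\subset[0,2]$. The scale $b^{-2n}$ is much finer than the natural scale $b^{-n}$ of $X_n$, and this allows the growth rate of $\xi_n$ to oscillate.

\begin{de}
We call $n$ \emph{separating} if any two distinct strings in $D_\alpha^n$ give sums $\sum_{k=1}^nd_kb^{-k}$ at distance at least $b^{-2n}/(4b)$.
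\end{de}

\begin{lem}\label{lem-dioph}
Let $\alpha$ be irrational.
\begin{itemize}
\item[(i)] There are infinitely many separating $n$, and $\xi_n\gtrsim b^{2n}$ for these $n$.
\item[(ii)] $\displaystyle\liminf_{n\to\infty}\frac{\log\xi_n}{n\log b}\leq1+\frac2{w(\alpha)}$.
\end{itemize}
\end{lem}

\begin{proof}
By Dirichlet's theorem there are reduced fractions $P/Q$ with $Q$ arbitrarily large and $|\alpha-P/Q|<Q^{-2}$. Given one, choose $n$ with $2b^n\leq Q<2b^{n+1}$. Let $(u,v)\in\Z^2\setminus\{(0,0)\}$ with $|v|<b^n$. Then $uQ+vP\neq0$, because $P$ and $Q$ are coprime and $|v|<Q$. Hence
$$
|u+v\alpha|\geq\frac1Q-\frac{|v|}{Q^2}\geq\frac1{2Q}\geq\frac{b^{-n}}{4b}.
$$
The sums of two distinct strings differ by $b^{-n}(u+v\alpha)$ for such a pair $(u,v)$. So $n$ is separating. As $\#D_\alpha=b^2$, this proves (i).

For (ii), let $0<w<w(\alpha)$. There are fractions $P/Q$ with $Q$ arbitrarily large and $|\alpha-P/Q|<Q^{-w}$. Choose $n$ with $b^{2n}\leq Q^w<b^{2n+2}$. Replacing $\alpha$ by $P/Q$ moves each point of $X_n$ by at most $b^{-2n}$, and moves it into $(Qb^n)^{-1}\Z$. Therefore $\xi_n\lesssim Qb^n\lesssim b^{n+2n/w}$. Now let $w$ increase to $w(\alpha)$.
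\end{proof}

For $J\subset\{n+1,\ldots,2n\}$, let $X_{n,J}$ be the set of all sums $\sum_{k=1}^\infty d_kb^{-k}$ such that $d_k\in D_\alpha$ for all $k$, and $d_k=0$ for $k\in\{n+1,\ldots,2n\}\setminus J$.

\begin{lem}\label{lem-pattern}
We have $N(X_{n,J},b^{-2n})\lesssim\xi_n^{1/2}\,b^{n+\#J}$.
\end{lem}

\begin{proof}
In such a sum, the first $n$ terms add up to a point of $X_n$. There are at most $b^{2\#J}$ choices for the next $n$ terms, and the remaining terms contribute at most $2b^{-2n}$. Hence $N(X_{n,J},b^{-2n})\lesssim\xi_nb^{2\#J}$. We also have $N(X_{n,J},b^{-2n})\lesssim b^{2n}$, since $X_{n,J}\subset[0,2]$. The asserted bound is the geometric mean of these two.
\end{proof}

\section{The proof of Theorem \ref{thm-1}}\label{S-3}

The theorem rests on the following comparison between $\xi_n$ and the covering numbers of $K_{b,\alpha}$.

\begin{pro}\label{pro-aff}
For every $\alpha\in(0,1)$ and $n\in\N$,
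$$
\xi_n\,b^{3n}\leq N(K_{b,\alpha},b^{-2n})\lesssim\xi_n^{1/2}\,b^{4n}(2+1/b)^n.
$$
\end{pro}

\begin{proof}
By \eqref{e-aff}, $K_{b,\alpha}$ consists of the points
\begin{equation}\label{e-xyz}
(x,y,z)=\sum_{k=1}^\infty\big(x_kb^{-k},\ y_kb^{-k},\ z_kb^{-2k}\big),\qquad(x_k,y_k,z_k)\in\mathcal D_\alpha.
\end{equation}

For the lower bound, take arbitrary digits of the form $(x_k,0,z_k)$ for $k\leq n$, arbitrary digits $(0,y_k,0)$ with $0\leq y_k<b$ for $n<k\leq2n$, and the digit $(0,0,0)$ for $k>2n$. This shows that $K_{b,\alpha}$ contains the product
$$
X_n\times\{jb^{-2n}:\ 0\leq j<b^n\}\times\{jb^{-2n}:\ 0\leq j<b^{2n}\},
$$
which meets exactly $\xi_nb^{3n}$ cubes of the $b^{-2n}$-mesh.

For the upper bound, we group the points \eqref{e-xyz} according to the data
$$
(y_1,z_1),\ldots,(y_n,z_n)\quad\mbox{and}\quad y_{n+1},\ldots,y_{2n}.
$$
These data determine $y$ and $z$ up to an error of at most $b^{-2n}$. Put $J=\{n<k\leq2n:\ y_k=0\}$. Every $x_k$ belongs to $D_\alpha$, and $x_k=0$ whenever $y_k\neq0$. So $x\in X_{n,J}$, and by Lemma \ref{lem-pattern} the group meets $\lesssim\xi_n^{1/2}b^{n+\#J}$ cubes.

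Each pair $(y_k,z_k)$ takes $b^2+b-1$ values, and a given set $J$ arises from $(b-1)^{n-\#J}$ words $y_{n+1}\ldots y_{2n}$. It follows that
\begin{align*}
N(K_{b,\alpha},b^{-2n})&\lesssim\xi_n^{1/2}b^n(b^2+b-1)^n\sum_J(b-1)^{n-\#J}b^{\#J}\\
&=\xi_n^{1/2}b^n(b^2+b-1)^n(2b-1)^n.
\end{align*}
Finally, $(b^2+b-1)(2b-1)=2b^3+b^2-3b+1\leq b^3(2+1/b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
By Lemma \ref{lem-dioph}(i) and Proposition \ref{pro-aff}, we have $N(K_{b,\alpha},b^{-2n})\gtrsim b^{5n}$ for infinitely many $n$. Hence $\udim K_{b,\alpha}\geq5/2$. By Lemma \ref{lem-dioph}(ii) and Proposition \ref{pro-aff},
$$
\ldim K_{b,\alpha}\leq\frac14\Big(1+\frac2{w(\alpha)}\Big)+2+\frac{\log(2+1/b)}{2\log b},
$$
which is the second inequality of the theorem. If $b\geq5$, then $(2+1/b)^2\leq4.84<b$, so the last term is less than $1/4$. This gives the final assertion.
\end{proof}

\begin{rem}\label{rem-1}
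Let $b\geq5$.
\begin{itemize}
\item[(i)] The set of $\alpha$ for which $K_{b,\alpha}$ has no box-counting dimension is residual in $(0,1)$, since it contains the Liouville numbers. By Jarn\'ik's theorem (see \cite[Theorem 10.3]{Fbook}), the set $\{\alpha:\ w(\alpha)>w\}$ has Hausdorff dimension $2/w$ for $w\geq2$. So our set of parameters has Hausdorff dimension at least $1-2\log(2+1/b)/\log b$, which tends to $1$ as $b\to\infty$.
\item[(ii)] If $\alpha=P/Q$ is rational, then $\xi_n\leq2Qb^n+1$ for all $n$. Proposition \ref{pro-aff} then gives $\udim K_{b,\alpha}\leq\frac94+\frac{\log(2+1/b)}{2\log b}<\frac52$. Therefore $\alpha\mapsto\udim K_{b,\alpha}$ is nowhere continuous, and it fails to be lower semicontinuous at every irrational point.
\item[(iii)] The Cartesian power $K_{b,\alpha}^k\subset\R^{3k}$ is self-affine, and its lower and upper box-counting dimensions are $k$ times those of $K_{b,\alpha}$. So the gap can grow linearly with the ambient dimension.
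\end{itemize}
\end{rem}

\section{Repellers of $C^r$ expanding maps on the torus}\label{S-4}

This section contains the proof of Theorem \ref{thm-2}. We perturb a carpet with four columns, of which one contains $24$ rectangles and the other three contain two each.

Let $\Sigma=\{1,\ldots,30\}^\N$, with left shift $\sigma$. The letters $1,\ldots,6$ are called \emph{light}, and the letters $7,\ldots,30$ are called \emph{heavy}. For a heavy letter $i$ put $c(i)=0$. For a light letter $i$ define $c(i)$ and $e(i)$ by
$$
i+1=c(i)+e(i),\qquad c(i)\in\{2,4,6\},\quad e(i)\in\{0,1\}.
$$
Thus $c(i)$ is the column of $i$, and $e(i)$ distinguishes the two letters in a light column. Given a $1$-periodic $C^r$ function $h\geq0$ with $\|h\|_{C^1}\leq1/100$, consider the $C^r$ IFS
\begin{equation}\label{e-fi}
f_i(x,y)=\Big(\frac{x+h(y)+c(i)}8,\ \frac{y+2i}{64}\Big),\qquad i=1,\ldots,30.
\end{equation}
Its attractor is $K=\{(x(\bi),y(\bi)):\ \bi=(i_k)_{k=1}^\infty\in\Sigma\}$, where
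\begin{equation}\label{e-code}
x(\bi)=\sum_{k=1}^\infty8^{-k}\big(c(i_k)+h(y(\sigma^k\bi))\big),\qquad
y(\bi)=\sum_{k=1}^\infty2i_k64^{-k}.
\end{equation}

\begin{pro}\label{pro-surf}
Let $r\in\N$, $\epsilon\in(0,1/100)$ and $\theta>4$, and put $R=4r+1$. There is a $1$-periodic $C^r$ function $h\geq0$ with $\|h\|_{C^r}<\epsilon$ such that
\begin{itemize}
\item[(i)] $N(K,64^{-n})\gtrsim120^n(6/5)^{n/R}$ for infinitely many $n$;
\item[(ii)] $N(K,64^{-n})\lesssim30^{2\sqrt n}(30\theta)^n$ for infinitely many $n$.
\end{itemize}
\end{pro}

We first explain how the theorem follows from this proposition.

\begin{proof}[Proof of Theorem \ref{thm-2}, assuming Proposition \ref{pro-surf}]
Choose $h$ as in the proposition, with $\|h\|_{C^r}$ small and $\theta$ close to $4$. Then (i) and (ii) give the two dimension estimates. Put $g(y)=-h(64y)$. Then $\|g\|_{C^r}$ is as small as we wish, and so $T$ is expanding.

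The rectangle $Z=[-\frac1{20},\frac9{10}]\times[\frac1{100},\frac{99}{100}]$ embeds in the torus. The sets $f_i(Z)$ are pairwise disjoint and lie in the interior of $Z$. Moreover $T\circ f_i$ is the identity modulo $\Z^2$, so $T=f_i^{-1}$ on $f_i(Z)$. Hence $K$ is the set of points whose forward orbit stays in the open set $\bigcup_if_i({\rm int}\,Z)$, and \eqref{e-code} conjugates $\sigma$ to $T|_K$.
\end{proof}

\subsection{Construction of the perturbation}

Let $L_1\geq2$ be a large integer, and define $L_{m+1}=L_m^3$ for $m\geq1$.

\begin{de}
A \emph{marked word of order $L$}, where $L\in\{L_1,L_2,\ldots\}$, is a word $u=u_1\ldots u_{2L+1}$ consisting of one light letter, then $L$ heavy letters, and then $L$ light letters. Its \emph{value} is
$$
v(u)=8^{-RL}\sum_{j=1}^Le(u_{L+1+j})\,8^{-j}\in[0,8^{-RL}].
$$
An \emph{occurrence} in $\bi\in\Sigma$ is a pair $(k,u)$ such that $k\geq1$, $u$ is a marked word and $i_{k+1}\ldots i_{k+|u|}=u$, where $|u|$ is the length of $u$. We say that it \emph{occupies} the places $k+1,\ldots,k+|u|$.
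\end{de}

The heavy letters of an occurrence form a maximal run of heavy letters in $\bi$, and this run determines the occurrence.

Fix a $C^\infty$ function $\chi:\R\to[0,1]$ which is supported in $(0,1)$ and equals $1$ on $[\frac2{63},\frac{60}{63}]$. This interval contains $y(\Sigma)$. For a word $u$ put
$$
y_u=\sum_{k=1}^{|u|}2u_k64^{-k},\qquad I_u=[y_u,\,y_u+64^{-|u|}],\qquad
\chi_u(y)=\chi\big(64^{|u|}(y-y_u)\big).
$$
The intervals $I_u$ with $|u|=n$ are at mutual distance at least $64^{-n}$, and $\chi_u$ is supported in $I_u$. Hence $\chi_u(y(\bi))$ equals $1$ if $\bi$ begins with $u$, and equals $0$ otherwise. Define
$$
h=\sum_{u\ {\rm marked}}v(u)\chi_u\quad\mbox{on }[0,1].
$$
This function vanishes near $0$ and $1$, and we extend it periodically. The terms of a fixed order $L$ have disjoint supports, so their sum has $C^r$ norm at most
$$
\|\chi\|_{C^r}\,64^{r(2L+1)}\,8^{-RL}=64^r\|\chi\|_{C^r}\,8^{-L}.
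$$
Thus the series converges in $C^r$. We now fix $L_1$ so large that $\|h\|_{C^r}<\epsilon$ and
\begin{equation}\label{e-theta}
\frac4\theta+\sum_{L\geq L_1}\Big(\frac6{\theta^2}\Big)^L\leq1.
\end{equation}
With this choice of $h$, formula \eqref{e-code} becomes
\begin{equation}\label{e-x}
x(\bi)=\sum_{k=1}^\infty c(i_k)8^{-k}+\sum_{(k,u)}8^{-k}v(u),
\end{equation}
where the second sum runs over all occurrences in $\bi$. In words, a heavy run of length $L_m$ followed by $L_m$ light letters causes the bits $e(\cdot)$ of those letters to be copied into the horizontal coordinate.

\subsection{Proof of Proposition \ref{pro-surf}(i)}

Let $L=L_m$ and $n=RL$. Let $\Gamma$ be the set of $\bi\in\Sigma$ such that
\begin{itemize}
\item[(a)] $i_{n-L}=1$, and $i_k$ is heavy for $n-L<k\leq n$;
\item[(b)] $i_k$ is light for $n<k\leq n+L$;
\item[(c)] $i_k\in\{1,3,5,7\}$ for $n+L<k\leq2n$, and $i_k=7$ for $k>2n$.
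\end{itemize}
The first $n-L-1$ letters are unrestricted, so
$$
\#\Gamma=30^{n-L-1}\,24^L\,6^L\,4^{n-L}=\tfrac1{30}\,120^n(6/5)^L.
$$
It therefore suffices to show that distinct elements of $\Gamma$ code points at distance at least $64^{-n}$.

If two sequences differ in the first $n$ places, then their vertical coordinates are at least $64^{-n}$ apart. So fix $i_1\ldots i_n$. We classify the occurrences in $\bi\in\Gamma$ by the position of their heavy run.
\begin{itemize}
\item If the run lies before place $n-L$, then the occurrence ends no later than place $n-L$, because $i_{n-L+1}$ is heavy. These occurrences are determined by $i_1\ldots i_n$.
\item The run in (a) gives exactly one occurrence. It has order $L$ and $k=n-L-1$.
\item If the run lies after place $n+L$, then the occurrence has value $0$, because $e(1)=e(3)=e(5)=0$.
\end{itemize}
Hence, by \eqref{e-x} and the equality $RL=n$,
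$$
x(\bi)=x_0+\sum_{k=n+1}^{2n}c(i_k)8^{-k}+\sum_{j=1}^Le(i_{n+j})\,8^{-(2n-L-1+j)},
$$
where $x_0$ depends only on $i_1\ldots i_n$. The places $2n-L-1+j$ lie between $n+1$ and $2n$. As $c(i_k)\in\{0,2,4,6\}$, no carry occurs when the last two sums are added in base $8$. So $x(\bi)-x_0$ is a multiple of $8^{-2n}=64^{-n}$, and its digits determine $c(i_k)$ for $n<k\leq2n$ and $e(i_{n+j})$ for $1\leq j\leq L$. By (b) and (c), these numbers determine $\bi$. This proves (i).\qed

\subsection{Proof of Proposition \ref{pro-surf}(ii)}

Let $L=L_m$ and $n=L^2$. The argument has three steps.

\smallskip
{\sl Step 1. Discarding small terms.} If an occurrence $(k,u)$ of order $L'$ occupies a place beyond $2n$, then $k\geq2n-2L'$. The total contribution of such occurrences to \eqref{e-x} is at most
$$
\sum_{L'\geq1}\ \sum_{k\geq2n-2L'}8^{-k-RL'}\lesssim8^{-2n},
$$
since $R\geq5$. The terms $c(i_k)8^{-k}$ with $k>2n$ also contribute $\lesssim8^{-2n}$. Every remaining occurrence lies within the first $2n$ places. Its order is less than $n<L_{m+1}$, and so is at most $L$.

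\smallskip
{\sl Step 2. Data which determine the point.} For $n<k\leq2n$ define a symbol $\gamma_k$ as follows. If $k$ is one of the last $L'$ places of an occurrence of some order $L'$ lying within $\{n+1,\ldots,2n\}$, let $\gamma_k$ be the pair $(c(i_k),e(i_k))$. Otherwise let $\gamma_k=c(i_k)$.

A letter $i$ is heavy exactly when $c(i)=0$. So the word $\gamma=\gamma_{n+1}\ldots\gamma_{2n}$ determines the positions and values of all occurrences lying within $\{n+1,\ldots,2n\}$. Any other occurrence left after Step 1 begins at a place at most $n$, and hence ends at a place at most $n+2L$. Consequently, the words $i_1\ldots i_{n+2L}$ and $\gamma$ together determine $x(\bi)$ and $y(\bi)$ up to an error $\lesssim64^{-n}$.

\smallskip
{\sl Step 3. Counting the data.} Apart from their first letters, distinct occurrences occupy disjoint sets of places. Hence $\gamma$ is a concatenation of pieces of two kinds:
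\begin{itemize}
\item a single symbol from $\{0,2,4,6\}$;
\item $L'$ zeros followed by $L'$ pairs, for some $L'\geq L_1$; there are $6^{L'}$ such pieces, each of length $2L'$.
\end{itemize}
Let $W_p$ be the number of such concatenations of total length $p$, with $W_0=1$ and $W_p=0$ for $p<0$. Then
$$
W_p\leq4W_{p-1}+\sum_{L'\geq L_1}6^{L'}W_{p-2L'}\qquad(p\geq1).
$$
By \eqref{e-theta} and induction, $W_p\leq\theta^p$. Together with Step 2, this gives $N(K,64^{-n})\lesssim30^{n+2L}\theta^n$, which is (ii).\qed

\section{A direct product of two $C^\infty$ IFSs on the line}\label{S-5}

We now prove Theorem \ref{thm-3}. In the IFS below, certain letters write two decimal digits into the horizontal coordinate after long delays. At most scales these digits are added to one another, and much of their information is lost. When the length of the early block equals one of the delays, they land in different places.

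\subsection{Construction of the IFS}

Put $b=10^5$. In this section let $L_0=0$, $L_1=2$ and $L_{m+1}=L_m^3$ for $m\geq1$. For integers $j\geq0$ define
$$
\tau(j)=L_m^2\quad\mbox{if }L_{m-1}\leq j<L_m.
$$
Then $\tau(j)\geq(j+1)^2$. Fix a $C^\infty$ function $\chi:\R\to[0,1]$ which is supported in $(\frac14,1)$, equals $1$ on $[\frac12,\frac34]$, and satisfies $|\chi'|\leq10$. Set
$$
h_s(x)=\sum_{j=0}^\infty b^{-s\tau(j)}\chi(b^jx),\qquad s=1,2.
$$
The terms of each series have disjoint supports, and the $j$-th term has $C^r$ norm at most $\|\chi\|_{C^r}b^{rj-(j+1)^2}$. So $h_1$ and $h_2$ are $C^\infty$. They vanish outside $(0,1)$ and satisfy $|h_s'|\leq10/b$.

Our alphabet has two kinds of letters. The \emph{linear letters} are the $1000$ numbers $c\in\{b/2+10j:\ 0\leq j<1000\}$, with maps
$$
f_c(x,y)=\Big(\frac{x+c}b,\ \frac y{b^3}\Big).
$$
The \emph{nonlinear letters} are the integer triples $(u,v,l)$ with $0\leq u,v\leq9$ and $0\leq l<b^3$, with maps
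$$
f_{u,v,l}(x,y)=\Big(\frac{x+uh_1(x)+vh_2(x)}b,\ \frac{y+l}{b^3}\Big).
$$
All these maps are orientation-preserving contracting diffeomorphisms of the form required in Theorem \ref{thm-3}, and they map $[0,1]^2$ into itself. Let $K$ be the attractor, and let $(x(\bi),y(\bi))$ be the point coded by an infinite word $\bi$.

We denote the $k$-th letter of $\bi$ by $c_k$ or $(u_k,v_k,l_k)$, according to its kind, and set the unused variables equal to $0$. Let $j_k\in\{0,1,\ldots,\infty\}$ be the number of consecutive nonlinear letters immediately after place $k$.

\begin{lem}\label{lem-delay}
With the convention $b^{-\tau(\infty)}=0$, we have
\begin{equation}\label{e-delay}
x(\bi)=\sum_{k=1}^\infty b^{-k}\big(c_k+u_kb^{-\tau(j_k)}+v_kb^{-2\tau(j_k)}\big),\qquad
y(\bi)=\sum_{k=1}^\infty l_kb^{-3k}.
\end{equation}
\end{lem}

\begin{proof}
The formula for $y(\bi)$ is clear. Since
$$
x(\bi)=\sum_{k=1}^\infty b^{-k}\big(c_k+u_kh_1(x(\sigma^k\bi))+v_kh_2(x(\sigma^k\bi))\big),
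$$
it suffices to show that $h_s(x(\bi))=b^{-s\tau(j)}$ whenever $\bi$ begins with exactly $j$ nonlinear letters. If $j=\infty$, then $x(\bi)=0$ and this is true. For finite $j$ it follows from the estimate
\begin{equation}\label{e-loc}
\frac12\leq b^jx(\bi)\leq\frac35+18\sum_{p=0}^{j-1}b^{p-\tau(p)}<\frac34.
\end{equation}
The last inequality holds because $p-\tau(p)\leq-p-1$. The other two are proved by induction on $j$. For $j=0$ they hold because $b/2\leq c<3b/5$ for every linear letter $c$. Suppose that they hold for $j$, and that $\bi$ begins with exactly $j+1$ nonlinear letters. Then \eqref{e-loc} applies to $\sigma\bi$, and so
$$
b^{j+1}x(\bi)=b^jx(\sigma\bi)+b^j\big(u_1b^{-\tau(j)}+v_1b^{-2\tau(j)}\big).
$$
This gives \eqref{e-loc} for $j+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-3}}

We estimate $N(K,b^{-3n})$ along two sequences of integers $n$.

\smallskip
{\sl Step 1. A lower bound for $n=L_m^2$.} Write $L=L_m$, where $m\geq2$. Divide the first $n$ places into $L$ blocks of length $L$. Fill each block with $L-1$ nonlinear letters followed by the linear letter $b/2$. Call a nonlinear place $k$ \emph{free} if $j_k\geq L_{m-1}$. Then $\tau(j_k)=n$ at every free place, and the number of free places is
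$$
n^*=L(L-1-L_{m-1})=(1-o(1))n\qquad\mbox{as }m\to\infty.
$$
Use arbitrary nonlinear letters at the free places, and the letter $(0,0,0)$ at the other nonlinear places. Use arbitrary linear letters at the places $n+1,\ldots,3n$, and the letter $b/2$ at all later places.

By Lemma \ref{lem-delay}, for these words
$$
x(\bi)=x_0+\sum_{k=n+1}^{3n}c_kb^{-k}+\sum_{k\ {\rm free}}\big(u_kb^{-(k+n)}+v_kb^{-(k+2n)}\big),
$$
where $x_0$ is a constant. Each place between $n+1$ and $3n$ receives at most one of the digits $u_k,v_k$, and each $c_k$ is a multiple of $10$. So there are no carries in base $b$, and $x(\bi)-x_0$ is a multiple of $b^{-3n}$ which determines all the $c_k,u_k,v_k$. Similarly, $y(\bi)$ is a multiple of $b^{-3n}$ which determines all the $l_k$. Hence $N(K,b^{-3n})\gtrsim(100b^3)^{n^*}1000^{2n}$, and
\begin{equation}\label{e-up}
\udim K\geq\frac{\log(10^8b^3)}{\log b^3}.
\end{equation}

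\smallskip
{\sl Step 2. An upper bound for $n=L_m^3$.} Again write $L=L_m$, and let $\bi$ be arbitrary. If $j_k\geq L$, then $\tau(j_k)\geq n^2\geq3n$. So at the cost of an error $\lesssim b^{-3n}$, we may delete from the formula for $x(\bi)$ all terms with $k>3n$, and the terms involving $u_k,v_k$ for which $j_k\geq L$. For the remaining terms, $\tau(j_k)\leq L^2$. It follows that the point coded by $\bi$ is determined, up to an error $\lesssim b^{-3n}$, by the following data.
\begin{itemize}
\item[(a)] The pairs $(c_k,l_k)$ for $k\leq n$. There are $(b^3+1000)^n$ possibilities.
\item[(b)] The triples $(c_k,u_k,v_k)$ for $n<k\leq3n+L$. There are $1100^{2n+L}$ possibilities. For $n<k\leq3n$, these triples also determine $\min\{j_k,L\}$.
\item[(c)] The sum of the numbers $u_kb^{-k-\tau(j_k)}+v_kb^{-k-2\tau(j_k)}$ over those $k\leq n$ for which $j_k<L$.
\end{itemize}
The sum in (c) has the form $\sum_{p=1}^{n'}z_pb^{-p}$, where $n'=n+2L^2$ and the $z_p$ are non-negative integers with $\sum_pz_p\leq18n$. With $t=18/19$, the number of such vectors $(z_p)$ is at most
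$$
t^{-18n}\sum_{z_1,\ldots,z_{n'}\geq0}t^{z_1+\cdots+z_{n'}}=(19/18)^{18n}\,19^{n'}\leq3^n19^{n'}.
$$
Multiplying the three counts and using $L^2=o(n)$, we obtain
\begin{equation}\label{e-low}
\ldim K\leq\frac{\log\big(57\cdot1100^2\,(b^3+1000)\big)}{\log b^3}<\frac{\log(7\cdot10^7b^3)}{\log b^3}.
\end{equation}
The theorem follows from \eqref{e-up} and \eqref{e-low}.\qed

\section{Self-affine measures on the plane}\label{S-6}

To prove Theorem \ref{thm-4} we return to the notation of Section \ref{S-2}. Fix a Liouville number $\alpha\in(0,1)$, so that by Lemma \ref{lem-dioph}(ii),
\begin{equation}\label{e-liou}
\liminf_{n\to\infty}\frac{\log\xi_n}{n\log b}\leq1.
\end{equation}
Let $B={\rm diag}(b^{-1},b^{-2})$. If $V_1,V_2,\ldots$ are independent, identically distributed random vectors in a finite set $\mathcal D\subset\R^2$, then the law $\mu$ of $\sum_{k\geq1}B^kV_k$ is a self-affine measure for the IFS $\{x\mapsto B(x+v)\}_{v\in\mathcal D}$. We shall use subsets of
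$$
\mathcal E=D_\alpha\times\{0,\ldots,b^2-1\}.
$$

\begin{lem}\label{lem-max}
Let $n$ be separating. Let $V_1,V_2,\ldots$ be independent random vectors in $\mathcal E$, and suppose that $V_1,\ldots,V_n$ are uniformly distributed on a set $\mathcal D\subset\mathcal E$. Then the law of $\sum_{k\geq1}B^kV_k$ gives mass $\lesssim(\#\mathcal D)^{-n}$ to every square of side $b^{-2n}$.
\end{lem}

\begin{proof}
Consider the sums $\sum_{k=1}^nB^kv_k$ of two distinct strings in $\mathcal E^n$. If the strings of second coordinates differ, the sums are at least $b^{-2n}$ apart. Otherwise the strings of first coordinates differ, and the sums are at least $b^{-2n}/(4b)$ apart. So any square of side $b^{-2n}$ contains the sums of $\lesssim1$ strings. The lemma follows by conditioning on $(V_k)_{k>n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-4} for $q>1$]
Choose an integer $b>4^{q/(q-1)}$, and let the $V_k$ be uniformly distributed on
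$$
\mathcal D=(D_\alpha\times\{0\})\cup(\{0\}\times\{0,\ldots,b^2-1\}).
$$
This set has $2b^2-1$ elements. By Lemmas \ref{lem-max} and \ref{lem-moment}, $S_q(\mu,b^{-2n})\lesssim b^{-2n(q-1)}$ for all separating $n$. Hence $\overline D_q(\mu)\geq1$.

Now let $n$ be arbitrary. Consider the event that $V_k$ has second coordinate $0$ for $k\leq n$, and first coordinate $0$ for $n<k\leq2n$. It has probability at least $4^{-n}$. On this event, $\sum_kB^kV_k$ lies within distance $\lesssim b^{-2n}$ of $X_n\times\{0\}$. Applying Lemma \ref{lem-moment} to the conditional law, we get
$$
S_q(\mu,b^{-2n})\gtrsim4^{-qn}\xi_n^{1-q}.
$$
By \eqref{e-liou} and the choice of $b$,
$$
\underline D_q(\mu)\leq\frac12+\frac{q\log4}{2(q-1)\log b}<1.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-4} for $0<q<1$]
Put $\kappa=1-q$. Choose an integer $b$ with $b^\kappa>64$, and define $\rho\in(0,1/2)$ by $\rho^q=b^{-\kappa}$. Declare each place $k$ to be \emph{active} with probability $\rho$, independently of the others. At an active place let $V_k$ be uniformly distributed on $\mathcal E$, and at any other place let $V_k=0$. The vectors $V_k$ are independent and identically distributed, so they define a self-affine measure $\mu$.

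Let $I\subset\{1,\ldots,n\}$ and $J\subset\{n+1,\ldots,2n\}$. Denote by $p_{I,J}$ the probability that $I\cup J$ is the set of active places up to $2n$, and by $\mu_{I,J}$ the corresponding conditional law of $\sum_kB^kV_k$. Then
$$
\mu=\sum_{I,J}p_{I,J}\,\mu_{I,J},\qquad p_{I,J}^q\leq b^{-\kappa(\#I+\#J)}.
$$

First let $n$ be separating, and take $I=\{1,\ldots,n\}$ and $J=\emptyset$. Then $p_{I,J}^q\geq2^{-n}b^{-\kappa n}$. Since $\#\mathcal E=b^4$, Lemmas \ref{lem-max} and \ref{lem-moment} give $S_q(\mu_{I,J},b^{-2n})\gtrsim b^{4\kappa n}$. Hence $S_q(\mu,b^{-2n})\gtrsim2^{-n}b^{3\kappa n}$, and
$$
\overline D_q(\mu)\geq\frac32-\frac{\log2}{2\kappa\log b}>\frac32-\frac1{12}=\frac{17}{12}.
$$

Now let $n$, $I$ and $J$ be arbitrary. The measure $\mu_{I,J}$ is carried by a product $X_{n,J}\times Y_I$, where $N(Y_I,b^{-2n})\lesssim b^{2\#I}$. Since $t\mapsto t^q$ is subadditive, Lemmas \ref{lem-moment} and \ref{lem-pattern} give
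\begin{align*}
S_q(\mu,b^{-2n})&\leq\sum_{I,J}p_{I,J}^q\,S_q(\mu_{I,J},b^{-2n})\\
&\lesssim\sum_{I,J}b^{-\kappa(\#I+\#J)}\big(\xi_n^{1/2}b^{n+\#J+2\#I}\big)^\kappa
\leq4^n\big(\xi_n^{1/2}b^{2n}\big)^\kappa.
\end{align*}
By \eqref{e-liou},
$$
\underline D_q(\mu)\leq\frac54+\frac{\log4}{2\kappa\log b}<\frac54+\frac16=\frac{17}{12}.\qedhere
$$
\end{proof}

\section{The proof of Corollary \ref{cor-5} and open questions}\label{S-7}

\begin{proof}[Proof of Corollary \ref{cor-5}]
Let $\{f_i\}_{i=1}^\ell$ be an IFS on $\R^d$ whose attractor $K$ has no box-counting dimension. For $0<\eta<1/(\ell+1)$, put $g_i(t)=\eta t+i/(\ell+1)$. These maps send $[0,1]$ to disjoint subintervals of $(0,1)$. Their attractor $C_\eta$ has box-counting dimension $s_\eta=\log\ell/\log(1/\eta)$.

The attractor $\widetilde K$ of the IFS $\{(t,z)\mapsto(g_i(t),f_i(z))\}_{i=1}^\ell$ is strongly separated. It is contained in $C_\eta\times K$, and it projects onto $K$. So for small $\eta$,
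$$
\ldim\widetilde K\leq s_\eta+\ldim K<\udim K\leq\udim\widetilde K.
$$
Applied to Theorem \ref{thm-1}, this proves (i). A strongly separated attractor is a repeller of any smooth map which agrees with the inverse branches near the first-level pieces, and the dynamics on it is a full shift. So the same construction, applied to Theorem \ref{thm-3}, proves (ii).

Next suppose that the $f_i$ preserve orientation and map a closed box $Z$ onto disjoint subsets of its interior. This holds for the IFS \eqref{e-fi}. It also holds for the IFS just used in (ii), with $Z=[0,1]\times[-1,2]^2$. On the disjoint boxes $Z_i=g_i([0,1])\times Z$ define
\begin{equation}\label{e-F}
F(t,z)=(g_i^{-1}(t),f_i(z)).
\end{equation}
The images $F(Z_i)$ are disjoint. The maximal invariant set of $F$ in $\bigcup_iZ_i$ is $C_\eta\times K$, which lies in the interior of this union. It is hyperbolic, since $F$ expands the first factor and contracts the second, and the itineraries conjugate $F$ on it to the two-sided full shift. Its lower and upper box-counting dimensions are $s_\eta+\ldim K$ and $s_\eta+\udim K$.

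It remains to extend $F$ to a diffeomorphism of $\R^{d+1}$. By the disc theorem (see \cite[Chapter 8, Section 3]{Hir}), an orientation-preserving $C^\infty$ embedding of a finite disjoint union of smooth closed discs in $\R^{d+1}$ into $\R^{d+1}$ has such an extension. Applying this to small smooth convex neighbourhoods of the $Z_i$ proves (iv).

For (iii), write the maps \eqref{e-fi} as $f_i=f_i^0\circ\Psi$, where $f_i^0$ is affine and $\Psi(x,y)=(x+h(y),y)$. Let $F_0$ be the $C^\infty$ diffeomorphism of $\R^3$ obtained as above from $\{f_i^0\}$ and the box $[-1,2]\times[0,1]$. This box contains $\Psi(Z)$, where $Z$ is the rectangle in Section \ref{S-4}. Hence $F_0\circ({\rm id}\times\Psi)$ is a $C^r$ diffeomorphism of $\R^3$ which extends \eqref{e-F}.
\end{proof}

We close with three cases which our constructions do not settle.

\medskip
\noindent{\bf Question 1}. Does every self-affine set in the plane have a box-counting dimension? By Theorem \ref{thm-4}, the corresponding statement for $L^q$ dimensions fails for arbitrarily small $q>0$.

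\medskip
\noindent{\bf Question 2}. Does every repeller of a $C^\infty$ surface map have a box-counting dimension?

\medskip
\noindent{\bf Question 3}. Does the box-counting dimension exist for every self-affine set generated by maps with algebraic coefficients? By Roth's theorem, all the parameters $\alpha$ for which Theorem \ref{thm-1} gives a counterexample are transcendental.

\end{document}
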